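\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\cube}{\{\pm1\}^p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
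\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}

\title{Learning functions of halfspaces with covariate filtering:\\ Polynomial time on the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider learning an arbitrary Boolean function of $k$ halfspaces, to accuracy $\epsilon$, from uniformly random points of $\cube$. Existing algorithms either use membership queries or take superpolynomial time, even for an intersection of two halfspaces with noiseless labels. We give an algorithm that uses only random examples and runs in time $\poly(p,1/\epsilon)$ for every fixed $k$. It also tolerates arbitrary labels and adversarial replacement of an $\eta$ fraction of the sample: for every fixed $\delta>0$, its error is at most $(1+\delta)\opt+(2+\delta)\eta+\epsilon$. The method combines classical boosting with a filter on the covariates. The filter certifies that each reweighting of the sample resembles the uniform distribution outside a subspace of dimension $O(\log(1/\epsilon))$, and a subspace this small can be searched exhaustively.
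\end{abstract}

\section{Introduction}

A single halfspace can be learned by linear programming, but learning an intersection of two halfspaces is one of the oldest problems in learning theory. It has remained open even when the examples are uniform on the hypercube $\cube$. In that setting, Klivans, O'Donnell, and Servedio~\cite{KOS04} learned any function of $k$ halfspaces in time $p^{O(k^2/\epsilon^2)}$, which is polynomial only for constant accuracy $\epsilon$. Gopalan, Klivans, and Meka~\cite{GKM12} achieved time $O((pk/\epsilon)^{k+1})$ by querying labels at points of their choice. For random examples and $\epsilon=1/p$, the best bound we know is the recent $2^{\sqrt p(\log p)^{O(k)}}$ of Alman, Patel, and Servedio~\cite{APS26}, which holds under every distribution. As they point out, no $2^{o(p)}$ bound was known earlier at this accuracy, even for two halfspaces and uniform examples.

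A second line of work concerns noise. Let $\opt$ be the error of the best classifier in the class. Daniely~\cite{Dan15} showed that a homogeneous halfspace on the sphere can be learned to error $(1+\delta)\opt+\epsilon$ in polynomial time, for every fixed $\delta>0$. He asked for extensions to the hypercube, and to intersections and functions of halfspaces. On the hypercube, Chandrasekaran et al.~\cite{CKSV25} recently obtained error $O(\opt^{1/25})+\epsilon$ in polynomial time for one halfspace, along with a guarantee of the same type under adversarial contamination.

Our starting point is an idea from robust regression. Pensia, Jog, and Loh~\cite{PJL20} took the iterative filter designed for robust mean estimation~\cite{DKKLMS16} and used it for a different purpose: to enforce a deterministic \emph{stability} property of the covariates, under which a classical estimator is already accurate. We show that a suitable version of this idea answers both of the questions above.

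\subsection{Our contributions}

We prove that for every fixed $k$ and $\delta>0$, functions of $k$ halfspaces can be learned under the uniform distribution on $\cube$, from random examples, in time $\poly(p,1/\epsilon)$ and with error at most
\[
(1+\delta)\opt+(2+\delta)\eta+\epsilon .
\]
Here $\eta$ is the fraction of the sample that an adversary may replace (Theorem~\ref{thm:main}). The halfspaces have arbitrary weights and thresholds, and the algorithm needs to know neither $\opt$ nor $\eta$. The case $\opt=\eta=0$ gives, to our knowledge, the first polynomial-time algorithm for learning an intersection of two halfspaces from uniformly random points of the hypercube. The case $\eta=0$ answers Daniely's question for the hypercube and for functions of halfspaces at once. The degree of the polynomial depends on $k$ and $\delta$, and the output is not itself a function of $k$ halfspaces.

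The classical procedure that we run is boosting with logistic weights. It requires a weak predictor for every reweighting $\nu$ of the sample that inflates no point by more than a factor of $1/\epsilon$. These reweightings may concentrate near the decision boundary, so they cannot be stable in every direction. Our filter shows that the damage is confined to a subspace of dimension $O(\log(1/\epsilon))$. It either finds such a subspace, or finds a large set of points that consists almost entirely of outliers.

Two obstacles remain. First, the weights of a halfspace may span exponentially many orders of magnitude, and its linear form may be tiny on almost all of $\nu$. We absorb all such \emph{thin} forms into the subspace by a volume argument that keeps the dimension logarithmic. Second, a form may be tiny on only part of $\nu$. This is typical for $k\ge2$, since $\nu$ is spread over several facets. It is also not an exceptional event on the hypercube, where $x_1+x_2$ vanishes half of the time. We handle it by a recursion of constant depth. At each step, either every remaining form behaves like a known function plus independent Gaussian noise, or the sign of one form becomes known on a constant fraction of the mass.

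\subsection{Related work}

Under the uniform distribution on the hypercube, polynomial regression gives error $\opt+\epsilon$ in time $p^{\poly(k/\epsilon)}$~\cite{KKMS08}, and Kane~\cite{Kan14} improved the dependence on $k$ for intersections. Filtering extends such guarantees to contaminated samples~\cite{KSTV25,KSTV26}. In all of these results the exponent grows polynomially with $1/\epsilon$. For continuous distributions, a constant number of halfspaces is more tractable~\cite{BK97,Vem10}, and one halfspace can be learned to error $O(\eta)+\epsilon$ under contamination~\cite{ABL17,DKS18}. Those analyses use anti-concentration of linear forms, which fails on the hypercube. The algorithm of~\cite{CKSV25} instead locates the large weights of a single halfspace through its degree-one Fourier coefficients and applies the critical index method~\cite{Ser07}.

Several of our ingredients have precedents. Klivans, Long, and Servedio~\cite{KLS09} combined outlier removal with smooth boosting. Our boosting analysis adapts the agnostic boosters of Kalai and Kanade~\cite{KK09} and Feldman~\cite{Fel10}. The principle that a set of density $\epsilon$ has $O(\log(1/\epsilon))$ exceptional directions is familiar from Chang's lemma~\cite{Cha02}, and certifying a distribution through its moments is standard in testable learning~\cite{GKK23}. Under Gaussian marginals, low-degree moments have been used to find a subspace for exhaustive search~\cite{DKKTZ21,TV26}. Closest to our Section~\ref{sec:gauss} is the work of Diakonikolas et al.~\cite{DIKZ25}, who enlarge such a subspace using moments conditioned on cells and labels. Our termination arguments follow weak regularity lemmas~\cite{FK99} and the construction of barycentric spanners~\cite{AK08}. What we add is an efficient filter with a subspace of \emph{logarithmic} dimension, together with the treatment of thin and partly thin forms. These are what make the exhaustive search polynomial in $1/\epsilon$.

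\subsection{Organization}

Section~\ref{sec:setup} describes the model, the stability conditions, and the filter. Section~\ref{sec:gauss} approximates linear forms by known functions plus Gaussian noise, and Section~\ref{sec:thin} deals with thin forms. Section~\ref{sec:weak} builds the weak learner. Section~\ref{sec:boost} states and proves the main theorem, and Section~\ref{sec:disc} lists open questions. Standard tools and the analysis of the filter appear in the appendices.

\section{Background and problem setup}
\label{sec:setup}

For $x\in\cube$, we write $z=(1,x)\in\R^{p+1}$, and we denote the standard basis by $e_0,\dots,e_p$. The symbol $\|\cdot\|$ is the Euclidean or spectral norm, and $\Pi_E$ is the orthogonal projection onto a subspace $E$. We set $\sgn(0)=1$ and $\clip_R(s)=\max\{-R,\min\{s,R\}\}$. An expectation or probability involving only $x$ or $z$ refers to the uniform distribution unless a weighting is indicated. The notation $O(\cdot)$ may hide constants that depend on $k$ and $\delta$. \emph{Polynomial} means $n^{O(1)}$, where $n$ is the sample size.

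\subsection{Learning model}

A \emph{halfspace} is a function $x\mapsto\sgn\ip wz$, which we also identify with the set where it equals $1$. By Lemma~\ref{lem:weights}, we may always choose $w$ so that
\begin{equation}
\label{eq:weights}
\|w\|\le B:=(p+2)!\qquad\text{and}\qquad|\ip wz|\ge1\quad\text{for all }x\in\cube .
\end{equation}
Let $\cC_k$ be the class of functions $\Phi(f_1,\dots,f_k)$, where the $f_j$ are halfspaces and $\Phi:\{\pm1\}^k\to\{\pm1\}$ is arbitrary.

\begin{assumption}
\label{as:model}
The sample $S$ consists of $n$ i.i.d.\ copies of a pair $(x,y)$, where $x$ is uniform on $\cube$ and $y\in\{\pm1\}$ depends on $x$ in an arbitrary way.
\end{assumption}

We write $\err(h)=\P(h(x)\ne y)$ and $\opt=\min_{f\in\cC_k}\err(f)$.

\begin{definition}[Strong contamination, or nasty noise~\cite{BEK02}]
A multiset $T$ is an \emph{$\eta$-corrupted version} of $S$ if it is obtained by replacing at most $\eta n$ points of $S$ with arbitrary points of $\cube\times\{\pm1\}$. The replacements may depend on all of $S$. The points that were not replaced are called \emph{clean}.
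\end{definition}

A \emph{weighting} is a probability distribution $\nu$ on the points of $T$, and $\nu_\Omega$ denotes $\nu$ conditioned on a set $\Omega$. We call $\nu$ \emph{$\alpha$-smooth} if no point has mass above $1/(\alpha n)$. Throughout, $\alpha\le1/3$ is a parameter that will be a small constant multiple of $\epsilon$, and
\[
L:=\log(1/\alpha).
\]
We will have $n\ge\max\{p,1/\alpha\}$, so $2^{O(L)}$ is polynomial.

\subsection{Stability conditions}

The conditions in~\cite{PJL20} control first and second moments in every direction. We need control of the whole distribution, but only in most directions.

\begin{definition}[Stability modulo a subspace]
Let $0<\beta\le1/2$. A weighting $\nu$ is \emph{$\beta$-stable modulo} a subspace $E\subseteq\R^{p+1}$ if $e_0\in E$ and
\[
\big|\E_\nu e^{\ii\ip vz}-\E e^{\ii\ip vz}\big|\le\beta\qquad\text{for all }v\perp E\text{ with }\|v\|\le1/\beta .
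\]
\end{definition}

Stability is preserved when $E$ is enlarged. For $v$ as in the definition, $\E e^{\ii\ip vz}=\prod_l\cos v_l$ and
\begin{equation}
\label{eq:cos}
1-\E_\nu\cos\ip vz\le\beta+\|v\|^2/2 .
\end{equation}

\begin{lemma}
\label{lem:tail}
If $\nu$ is $\beta$-stable modulo $E$, then $\nu(|\ip vz|>s)\le2\beta+2\|v\|^2/s^2$ for all $v\perp E$ and $s>0$.
\end{lemma}

\begin{proof}
We may assume $\|v\|<s$. Every real random variable $X$ satisfies $\P(|X|>2/u)\le u^{-1}\int_{-u}^u(1-\E\cos tX)\,dt$ for $u>0$. Take $u=2/s$ and apply~\eqref{eq:cos} to $tv$, whose norm is at most $2\le1/\beta$.
\end{proof}

\begin{definition}[Thin and separated vectors]
A vector $w$ is \emph{$s$-thin} under $\nu$ if $\nu(|\ip wz|>s)\le s$. A family of vectors is \emph{separated} if each member is at distance at least $1/2$ from the span of the others.
\end{definition}

We fix
\[
\kappa=10^{-5},\qquad\theta=\kappa^2/32,\qquad r=\lceil5000L\rceil,
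\]
and for $w_1,\dots,w_r\in\R^{p+1}$ we define
\[
Z(w_1,\dots,w_r)=\big\{x\in\cube:\ |\ip{w_j}z|>\kappa\text{ for at most }2\kappa r\text{ indices }j\big\}.
\]

\subsection{Iterative filtering algorithm}
\label{sec:filter}

The following theorem, proved in Appendix~\ref{app:filter}, is the only place where we use the distribution of the covariates in $S$.

\begin{theorem}
\label{thm:filter}
For every $\beta\in(0,1/2]$, there are constants $\lambda\in(0,1/2]$ and $C$, depending only on $\beta$, such that the following holds. Let $n\ge CL(p^C+\log(1/\tau))/\alpha^3$. There is a family $\cZ$ of subsets of $\cube$, depending only on $p$, $\alpha$, and $\beta$, with three properties:
\begin{itemize}
\item[(i)] With probability at least $1-\tau$, every $Z\in\cZ$ contains the covariates of at most $2\alpha^3n$ points of $S$.
\item[(ii)] A polynomial-time algorithm, given any weighting $\nu$, returns either a set $Z\in\cZ$ with $\nu(Z)\ge\lambda$, or a subspace $E(\nu)$ of dimension at most $CL$ modulo which $\nu$ is $\beta$-stable.
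\item[(iii)] If $w_1,\dots,w_r$ are separated, then $Z(w_1,\dots,w_r)\in\cZ$.
\end{itemize}
\end{theorem}

We refer to the algorithm in (ii) as \emph{the filter}. A subroutine \emph{raises a flag} when it finds $Z\in\cZ$ with $\nu(Z)\ge\lambda$ for the weighting $\nu$ on which it is working. When this happens, we delete all data points with covariates in $Z$ and restart the entire algorithm. If $\nu$ is $\alpha$-smooth, at least $\lambda\alpha n$ points are deleted, and by (i) almost none of them is clean. The guarantees in Sections~\ref{sec:gauss}--\ref{sec:weak} concern runs in which no flag is raised. They hold for an arbitrary data set.

\section{Gaussian approximation}
\label{sec:gauss}

Inside the exceptional subspace we know nothing about $\nu$, so we use exhaustive search there.

\begin{lemma}
\label{lem:cover}
Let $0<\rho<1\le R$ be constants, let $\nu$ be a weighting, and let $\dim E=O(L)$. In polynomial time, we can compute a set $\cG\subseteq E\cap[-B,B]^{p+1}$ such that, with probability at least $1-2^{-n}$, every $h\in E$ with $\|h\|\le B$ has some $\tilde h\in\cG$ with
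\[
\nu\big(|\clip_R\ip hz-\clip_R\ip{\tilde h}z|>\rho\big)\le\rho .
\]
\end{lemma}

\begin{proof}
The inequality $\clip_Rs-\clip_Rs'>\rho$ holds exactly when $s-s'>\rho$, $s>-R+\rho$, and $s'<R-\rho$. Hence the event in the statement is a fixed Boolean combination of six linear inequalities in $\Pi_Ez$. As $h$ and $\tilde h$ range over $E$, these events form a class of VC dimension $O(L)$. By Lemma~\ref{lem:net}, a sample $z_1,\dots,z_M$ from $\nu$ of size $M=O(L)$ meets every such event of mass above $\rho$, with probability at least $1/2$.

For each choice of multiples $s_1,\dots,s_M$ of $\rho$ in $[-R-\rho,R+\rho]$, we look for $\tilde h\in E\cap[-B,B]^{p+1}$ satisfying $|\clip_R\ip{\tilde h}{z_i}-s_i|\le\rho/2$ for all $i$. This is a linear program, and we add a solution to $\cG$ if one exists. There are $2^{O(L)}$ choices. Any given $h$ is feasible for one of them, and the corresponding $\tilde h$ is within $\rho$ of $h$, after clipping, at every $z_i$. The event in the statement thus misses the sample and has mass at most $\rho$. Finally, we take the union of the sets from $n$ independent repetitions.
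\end{proof}

Until Section~\ref{sec:boost}, we assume that every use of Lemma~\ref{lem:cover} succeeds. Our main result in this section says that linear forms close to $E$ can be written as known step functions plus Gaussian noise that is independent of the label.

\begin{proposition}
\label{prop:gauss}
For every $k\ge1$ and $\rho\in(0,1/4)$, there are constants $R\ge2$ and $\mu,\beta_0>0$, and a nondecreasing function $\chi:\R\to\R$ with finitely many values and $|\chi-\clip_R|\le\rho$, such that the following holds for $\beta\le\beta_0$.

Let $\nu$ be $\beta$-stable modulo $E$, where $\dim E=O(L)$. In polynomial time, calling the filter only on weightings $\nu_K$ with $\nu(K)\ge\mu$, we can list tuples $(g_1,\dots,g_k)$ with $\|g_j\|_\infty\le B+O(1)$. For any $w_1,\dots,w_k$ with $\|w_j\|\le B$ and $\dist(w_j,E)\le1$, some listed tuple has the following property. Put
\[
c_j=\chi(\ip{g_j}z),\qquad c=(c_1,\dots,c_k),\qquad\sigma_j=\dist(w_j-g_j,E).
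\]
Then $(x,y)\sim\nu$ can be coupled with a Gaussian vector $G$ that is independent of $(c,y)$, has $G_j\sim\cN(0,\sigma_j^2)$, and satisfies
\begin{equation}
\label{eq:coupling}
\max_j\big|\clip_1\ip{w_j}z-\clip_1(c_j+G_j)\big|\le\rho
\end{equation}
with probability at least $1-\rho$.
\end{proposition}

We call the level sets of $c$ the \emph{cells} of the tuple. Each cell is an intersection of $2k$ halfspaces, and the number of cells is at most a constant $N=N(k,\rho)$.

\begin{proof}
Let
\[
\rho_1=\frac\rho{5k},\qquad R=1+\frac2{\sqrt{\rho_1}},\qquad\chi(s)=\rho_1\Big\lfloor\frac{\clip_Rs}{\rho_1}\Big\rfloor,\qquad\mu=\frac{\rho_1}{2N}.
\]
A \emph{class} of a tuple is the set of data points with a given cell and a given label. A class is \emph{heavy} if its mass is at least $\mu$. The other classes have total mass at most $\rho_1$. Let $A$ be the constant of Lemma~\ref{lem:levy} for $k$ and $\rho_1$. Choose $\xi>0$ and $\beta_0\le\min\{\rho_1/4,1/A\}$ so small that
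\begin{equation}
\label{eq:xi}
\mu^{-1}\sqrt{2\beta_0+4A^2\xi^2}+\beta_0+2A\xi+A^4\xi^2\le1/A .
\end{equation}
Write $\Pi=\Pi_{E^\perp}$.

\paragraph{The list.}
We associate a set $\cA(g)$ of vectors in the unit ball of $E^\perp$ with each tuple $g$. It contains $\pm\Pi e_l$ for every $l$. For each heavy class $K$ of $g$, we also run the filter on $\nu_K$ and put $U_K=\Pi E(\nu_K)$. We add to $\cA(g)$ the points of the unit ball of $U_K$ whose coordinates, in an orthonormal basis, are multiples of $1/(2\sqrt{\dim U_K})$. There are $2^{O(L)}$ such points, and every unit vector of $U_K$ has inner product at least $1/2$ with one of them.

A \emph{move} replaces one $g_j$ by $g_j+\xi a$ for some $a\in\cA(g)$. Let $\cG$ be given by Lemma~\ref{lem:cover} with parameters $\rho_1$ and $R$. We list all tuples that can be reached from $\cG^k$ in at most $k/\xi^2$ moves. This takes polynomial time.

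\paragraph{Choice of the tuple.}
Given the $w_j$, let $h_j=\Pi_Ew_j$ and let $\tilde h_j\in\cG$ approximate $h_j$ as in Lemma~\ref{lem:cover}. Start from $g_j=\tilde h_j$, and write $v_j=\Pi(w_j-g_j)$. As long as $\ip{v_j}a\ge\xi$ for some $j$ and some $a\in\cA(g)$, make the corresponding move. It decreases $\|v_j\|^2$ by at least $2\xi^2-\xi^2$. Since $\|v_j\|\le1$ initially, we stop at a listed tuple. For this tuple and every heavy class $K$,
\begin{equation}
\label{eq:stop}
\sigma_j=\|v_j\|\le1,\qquad\|v_j\|_\infty\le\xi,\qquad\|\Pi_{U_K}v_j\|\le2\xi,\qquad g_j+v_j=\tilde h_j+\Pi w_j .
\end{equation}

\paragraph{The coupling.}
Let $V=(\ip{v_j}z)_{j\le k}$, and let $\Gamma$ be the Gram matrix of the $v_j$. Fix a heavy class $K$ and $t\in\R^k$ with $\|t\|_1\le A$. Put
\[
v=\sum_jt_jv_j,\qquad v''=\Pi_{U_K}v,\qquad v'=v-v''.
\]
All three vectors lie in $E^\perp$ and have norm at most $A\le1/\beta$. Moreover, $\|v\|_\infty\le A\xi$ and $\|v''\|\le2A\xi$. The vector $v'$ is orthogonal to both $E$ and $U_K$, and hence to $E(\nu_K)$. Therefore
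\begin{align*}
\big|\E_{\nu_K}e^{\ii\ip vz}-\E_{\nu_K}e^{\ii\ip{v'}z}\big|&\le\mu^{-1}\E_\nu\big|e^{\ii\ip{v''}z}-1\big|\le\mu^{-1}\sqrt{2\beta+4A^2\xi^2},\\
\big|\E_{\nu_K}e^{\ii\ip{v'}z}-\E e^{\ii\ip{v'}z}\big|&\le\beta,\\
\big|\E e^{\ii\ip{v'}z}-\E e^{\ii\ip vz}\big|&\le\E|\ip{v''}z|\le2A\xi,\\
\big|\E e^{\ii\ip vz}-e^{-\|v\|^2/2}\big|&\le\textstyle\sum_lv_l^4\le A^4\xi^2 .
\end{align*}
The first line uses Cauchy--Schwarz and~\eqref{eq:cos}, the second uses the stability of $\nu_K$, and the last uses $|\cos s-e^{-s^2/2}|\le s^4$.

Since $\|v\|^2=t^T\Gamma t$, inequality~\eqref{eq:xi} and Lemma~\ref{lem:levy} give a coupling of $\nu_K$ with $G\sim\cN(0,\Gamma)$ under which $\|V-G\|_\infty\le\rho_1$ with probability at least $1-\rho_1$. On the classes that are not heavy, we draw $G\sim\cN(0,\Gamma)$ independently. Then $G$ has the same law on every class, so it is independent of $(c,y)$. Also, $\|V-G\|_\infty\le\rho_1$ with probability at least $1-2\rho_1$.

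\paragraph{Conclusion.}
By Lemma~\ref{lem:tail}, each of $|\ip{\Pi w_j}z|$ and $|V_j|$ exceeds $R-1$ with probability at most $\rho_1$. Note that $\clip_1(s+s')=\clip_1(\clip_Rs+s')$ whenever $|s'|\le R-1$. Thus, outside an event of probability at most $(3k+2)\rho_1\le\rho$, we have for all $j$
\begin{align*}
\clip_1\ip{w_j}z&=\clip_1\big(\clip_R\ip{h_j}z+\ip{\Pi w_j}z\big)\\
&\approx\clip_1\big(\clip_R\ip{\tilde h_j}z+\ip{\Pi w_j}z\big)=\clip_1\ip{g_j+v_j}z\\
&=\clip_1\big(\clip_R\ip{g_j}z+V_j\big)\approx\clip_1(c_j+G_j).
\end{align*}
Here we used the last identity in~\eqref{eq:stop}. The two approximations have errors at most $\rho_1$ and $2\rho_1$, which proves~\eqref{eq:coupling}.
\end{proof}

\section{Thin directions}
\label{sec:thin}

Proposition~\ref{prop:gauss} describes $\ip wz$ up to an error that is small compared with $\dist(w,E)$. This says nothing about the sign of $\ip wz$ if the form is almost always smaller still. We now enlarge $E$ to exclude that possibility.

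\begin{proposition}
\label{prop:thin}
Let $\beta_0$ be the constant of Proposition~\ref{prop:gauss} for $k=1$ and $\rho=\theta$, and let $\beta\le\beta_0$. Given a weighting $\nu$, Algorithm~\ref{alg:thin} runs in polynomial time and returns a subspace $E$ of dimension $O(L)$ such that $\nu$ is $\beta$-stable modulo $E$, and
\[
\nu(|\ip wz|>\theta)>\theta\qquad\text{whenever }\|w\|\le B\text{ and }\dist(w,E)=1 .
\]
\end{proposition}

\begin{algorithm}[h]
\caption{Absorbing thin directions}
\label{alg:thin}
\begin{algorithmic}[1]
\State Run the filter to obtain $E(\nu)$, and let $\cL$ be an empty family of vectors
\Loop
\State While some member of $\cL$ is at distance less than $1/2$ from the span of the others, delete it
\State If $|\cL|=r$, raise a flag with the set $Z(\cL)$
\State $E\gets E(\nu)+\operatorname{span}\cL$
\State Compute the list of Proposition~\ref{prop:gauss} for $\nu$ and $E$, with $k=1$ and $\rho=\theta$
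\State If a listed $g$ has $\dist(2g,E)\ge1$ and $2g$ is $\kappa$-thin, add $2g$ to $\cL$; otherwise \Return $E$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{proof}
We first check that the flag in line 4 is legitimate. At that point $\cL$ is separated, so $Z(\cL)\in\cZ$ by Theorem~\ref{thm:filter}(iii). All its members are $\kappa$-thin, so Markov's inequality gives $\nu(Z(\cL))\ge1/2\ge\lambda$. In particular, we always have $|\cL|\le r$ and $\dim E=O(L)$.

To bound the running time, consider the volume of the parallelepiped spanned by $\cL$, which is $1$ for the empty family. An insertion does not decrease it, because the new vector is at distance at least $1$ from the span of the old ones. A deletion more than doubles it. Every inserted vector has norm $O(pB)$, so the volume never exceeds $(O(pB))^r$. There are therefore $O(r\log(pB))$ deletions, and at most $r$ more insertions than deletions.

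It remains to show that the algorithm does not stop while some $\theta$-thin $w$ has $\|w\|\le B$ and $\dist(w,E)=1$. Let $g$, $c$, $\sigma$, and $G$ be given by Proposition~\ref{prop:gauss} for this $w$. By~\eqref{eq:coupling},
\[
\P(|c+G|\le2\theta)\ge1-2\theta\ge1/2 .
\]
Since $G$ is independent of $c$, the left side is at most $2\theta/\sigma$ if $\sigma>0$. Hence $\sigma\le4\theta$, and $\dist(2g,E)\ge2(1-4\theta)\ge1$.

By Chebyshev's inequality, $\P(|G|>\kappa/4)\le256\theta^2/\kappa^2=\kappa^2/4$. So $|c|\le2\theta+\kappa/4$ with probability at least $1-2\theta-\kappa^2/4\ge1-\kappa$. On this event $|\ip gz|\le3\theta+\kappa/4\le\kappa/2$, because $|\chi-\clip_R|\le\theta$. Thus $2g$ is $\kappa$-thin, and line 7 makes an insertion.
\end{proof}

\begin{remark}
The number of insertions can be much larger than $L$. Roughly, each one improves the approximation to a thin vector by a constant factor. The deletions discard superseded approximations, and this is why the dimension stays logarithmic.
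\end{remark}

\section{Weak learning}
\label{sec:weak}

We now show that any correlation between the labels and $\cC_k$ can be detected on one of polynomially many simple sets.

\begin{proposition}
\label{prop:weak}
For every $k\ge1$ and $\delta\in(0,1)$, there are constants $\gamma\in(0,\delta]$ and $\mu_1,\beta_1>0$ such that the following holds for $\beta\le\beta_1$. Given a weighting $\nu$, we can compute in polynomial time a family $\cF$ of sets, each an intersection of $O(1)$ halfspaces, such that
\[
\max_{f\in\cC_k}\E_\nu[yf(x)]\ge\delta\quad\Longrightarrow\quad\max_{\Omega\in\cF}\big|\E_\nu[y\one_\Omega(x)]\big|\ge\gamma .
\]
Flags can be raised only for weightings $\nu_K$ with $\nu(K)\ge\mu_1$.
\end{proposition}

\begin{proof}
Set
\[
\zeta=\sqrt{\frac{\delta\theta^3}{2^{10}k}},\qquad\rho=\frac{\delta\theta\zeta}{64k},\qquad D=\Big\lceil\frac{32k}{\theta\delta}\Big\rceil,\qquad\mu_0=\frac\delta{16N^D},\qquad\gamma=\frac\delta{2N^D},
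\]
where $N=N(k,\rho)$. We use Proposition~\ref{prop:gauss} with parameters $(k,\rho)$ and, inside Algorithm~\ref{alg:thin}, with parameters $(1,\theta)$. Let $\beta_1$ be the smaller of the two values of $\beta_0$, and let $\mu_1$ be $\mu_0$ times the smaller of the two values of $\mu$.

\paragraph{The family.}
The only set of depth $0$ is $\cube$. Let $\Omega$ be a set of depth $d<D$ with $\nu(\Omega)\ge\mu_0$. We apply Proposition~\ref{prop:thin} to $\nu_\Omega$ to obtain a subspace $E_\Omega$, and then Proposition~\ref{prop:gauss} to $\nu_\Omega$ and $E_\Omega$. The intersections of $\Omega$ with the cells of the listed tuples are sets of depth $d+1$. Let $\cF$ contain all sets of depth at most $D$. It has polynomial size, and each member is an intersection of at most $2kD$ halfspaces.

\paragraph{A tree for the target.}
Let $f=\Phi(f_1,\dots,f_k)$ satisfy $\E_\nu[yf]\ge\delta$, where $f_j=\sgn\ip{w_j^*}z$ and $w_j^*$ satisfies~\eqref{eq:weights}. For the analysis, we build a tree whose nodes are members of $\cF$. Each node $\Omega$ carries a set of \emph{active} indices, and a fixed sign for every other index. Let $f_\Omega$ be the function obtained from $f$ by replacing each inactive $f_j$ with its fixed sign. The root is $\cube$, with all indices active. A node with $\nu(\Omega)<\mu_0$ is a \emph{light} leaf.

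At any other node of depth less than $D$, put $w_j=w_j^*/\max\{1,\dist(w_j^*,E_\Omega)\}$. Then $\|w_j\|\le B$, $\dist(w_j,E_\Omega)\le1$, and
\begin{equation}
\label{eq:thick}
\nu_\Omega(|\ip{w_j}z|>\theta)>\theta .
\end{equation}
Indeed, \eqref{eq:thick} follows from~\eqref{eq:weights} if $w_j=w_j^*$, and from Proposition~\ref{prop:thin} otherwise. Let $c$, $\sigma_j$, and $G$ be given by Proposition~\ref{prop:gauss} for these vectors. In the two cases below, probabilities refer to the coupling with $\nu_\Omega$.

\smallskip\noindent\emph{Case 1: $\sigma_j\ge\zeta$ for every active $j$.} We call $\Omega$ a \emph{final} leaf. Since $G$ is independent of $c$, we have $\P(|c_j+G_j|\le\rho)\le\rho/\zeta$ for active $j$. By~\eqref{eq:coupling}, $f_j=\sgn(c_j+G_j)$ for all active $j$, except with probability $\rho+k\rho/\zeta\le\delta/32$. Substitute these signs into $f_\Omega$ and average over $G$, which is independent of $(c,y)$. This gives a function $\varphi$ with values in $[-1,1]$ such that
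\begin{equation}
\label{eq:final}
\E_{\nu_\Omega}[yf_\Omega]\le\E_{\nu_\Omega}[y\varphi(c)]+\delta/16 .
\end{equation}

\smallskip\noindent\emph{Case 2: $\sigma_j<\zeta$ for some active $j$.} We fix one such $j$ and \emph{split} $\Omega$. Its children are its intersections with the cells. In each child with $|c_j|\ge\theta/2$, the index $j$ becomes inactive and receives the sign $\sgn c_j$.

By~\eqref{eq:coupling} and Chebyshev's inequality for the event $|G_j|>\theta/4$,
\[
|\clip_1\ip{w_j}z-\clip_1c_j|\le\rho+\theta/4<\theta/2,
\]
except with probability $\rho+16\zeta^2/\theta^2\le\delta\theta/(32k)$. When this inequality holds, $|c_j|\ge\theta/2$ implies $f_j=\sgn c_j$, and $|\ip{w_j}z|>\theta$ implies $|c_j|\ge\theta/2$. Together with~\eqref{eq:thick}, this shows:
\begin{itemize}
\item[(a)] The functions of the children disagree with $f_\Omega$ on a set of $\nu$-mass at most $\frac{\delta\theta}{32k}\nu(\Omega)$.
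\item[(b)] The children in which $j$ becomes inactive have total $\nu$-mass at least $\frac\theta2\nu(\Omega)$.
\end{itemize}

\paragraph{Summing the errors.}
Let $M_d$ be the total mass of the split nodes of depth $d$. Consider the sum, over nodes of depth $d$, of the mass times the number of active indices. It equals $k$ at the root, and by (b) it drops by at least $\theta M_d/2$ from depth $d$ to depth $d+1$. Hence
\[
\sum_{d<D}M_d\le2k/\theta,
\]
and some $d^*<D$ has $M_{d^*}\le\delta/16$. Cut the tree at depth $d^*$. Its leaves partition the hypercube. By (a), replacing $f$ with $f_\Omega$ on each leaf $\Omega$ changes $\E_\nu[yf]$ by at most $2\cdot\frac{\delta\theta}{32k}\cdot\frac{2k}\theta=\delta/8$.

The split nodes of depth $d^*$ have mass at most $\delta/16$. The light leaves have mass at most $N^D\mu_0=\delta/16$. Applying~\eqref{eq:final} to the remaining leaves, we obtain
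\[
\delta\le\E_\nu[yf]\le\frac{5\delta}{16}+\sum_{\Omega'}\big|\E_\nu[y\one_{\Omega'}]\big|,
\]
where $\Omega'$ ranges over the intersections of the final leaves with their cells. These sets belong to $\cF$, and there are at most $N^D$ of them. One of the terms is therefore at least $\gamma$.
\end{proof}

\section{Boosting with filtered covariates}
\label{sec:boost}

We can now state our main result.

\begin{theorem}
\label{thm:main}
For every $k\ge1$ and $\delta>0$, there are a constant $C$ and a randomized algorithm with the following guarantee. Let $\epsilon,\tau\in(0,1/2)$, let $S$ satisfy Assumption~\ref{as:model} with
\[
n\ge C(p/\epsilon)^C\log(1/\tau),
\]
and let $T$ be an $\eta$-corrupted version of $S$. Given $T$ and $\epsilon$, the algorithm runs in time $n^{O(1)}$ and outputs a circuit $\widehat h:\cube\to\{\pm1\}$ that satisfies, with probability at least $1-\tau$,
\[
\err(\widehat h)\le(1+\delta)\opt+(2+\delta)\eta+\epsilon .
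\]
\end{theorem}

\begin{remark}
Polynomial time with $\delta=0$ would give an efficient algorithm for learning parities with noise, already for $k=1$~\cite{KKMS08}. Since $\cC_k$ contains every function of $k$ coordinates, an exponent independent of $k$ would give fixed-polynomial algorithms for learning juntas.
\end{remark}

\begin{algorithm}[h]
\caption{Boosting with covariate filtering}
\label{alg:main}
\begin{algorithmic}[1]
\State $T'\gets T$
\State $H\gets0$
\Loop
\State $\omega_i\gets1/(1+e^{y_iH(x_i)})$ for each $(x_i,y_i)\in T'$
\State If $\sum_i\omega_i<\epsilon n$, \Return $\widehat h=\sgn H$
\State Compute the family $\cF$ of Proposition~\ref{prop:weak} for the weighting $\nu\propto\omega$
\State If a flag is raised with a set $Z$, delete the points with covariates in $Z$ from $T'$ and go to line 2
\State Find $h\in\{\pm\one_\Omega:\Omega\in\cF\}\cup\{\pm\sgn H\}$ maximizing $\E_\nu[yh]$
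\State If $\E_\nu[yh]\ge\gamma$, set $H\gets H+\frac\gamma2h$; otherwise \Return $\widehat h=\sgn H$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{proof}
After rescaling $\delta$ and $\epsilon$, it suffices to assume $\delta\le1/10$ and prove the bound $(1+8\delta)\opt+(2+8\delta)\eta+4\epsilon$. Take $\gamma$, $\mu_1$, and $\beta_1$ from Proposition~\ref{prop:weak}. Set $\beta=\beta_1$, take $\lambda$ from Theorem~\ref{thm:filter}, and let
\[
\alpha=\epsilon\min\{\mu_1,\lambda/2\}.
\]
None of $\gamma$, $\mu_1$, $\beta$, $\lambda$ depends on $\alpha$. We run Algorithm~\ref{alg:main}. Write $[\,\cdot\,]$ for $1/n$ times the sum over the current set $T'$, and let $e(h)=[\one\{h\ne y\}]$.

\paragraph{Filtering.}
The weighting in line 6 is $\epsilon$-smooth, so flags are raised only for $\alpha$-smooth weightings. Each flag deletes at least $\lambda\alpha n$ points, so there are at most $1/(\lambda\alpha)$ restarts. On the event in Theorem~\ref{thm:filter}(i), the number of clean points ever deleted is at most $2\alpha^2n/\lambda\le\epsilon n$.

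\paragraph{Number of rounds.}
The function $s\mapsto\log(1+e^{-s})$ has derivative $-\omega_i$ at $s=y_iH(x_i)$, and its second derivative is at most $2\omega_i$ within distance $1/2$ of this point. An update therefore decreases $[\log(1+e^{-yH})]$ by at least
\[
\Big(\frac{\gamma^2}2-\frac{\gamma^2}4\Big)[\omega]\ge\frac{\gamma^2\epsilon}4 .
\]
This quantity is nonnegative and starts below $1$, so there are at most $4/(\gamma^2\epsilon)$ updates between restarts. The total running time is polynomial. In particular, all uses of Lemma~\ref{lem:cover} succeed except with probability $n^{O(1)}2^{-n}\le\tau/3$.

\paragraph{Training error.}
We have $\omega_i\ge1/2$ where $\widehat h$ errs, and $\omega_i\le1/2$ elsewhere. If the algorithm stops in line 5, then $e(\widehat h)\le2[\omega]<2\epsilon$.

Suppose it stops in line 9, and let $f\in\cC_k$ attain $\opt$. Then $|[\omega y\widehat h]|\le\delta[\omega]$, and $[\omega yf]\le\delta[\omega]$ by Proposition~\ref{prop:weak}. Consequently,
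\[
e(\widehat h)-e(f)\le2\big[\omega\one\{f=y\ne\widehat h\}\big]-2\big[\omega\one\{\widehat h=y\ne f\}\big]=\big[\omega y(f-\widehat h)\big]\le2\delta[\omega].
\]
In addition,
\[
[\omega]=[\omega y\widehat h]+2\big[\omega\one\{\widehat h\ne y\}\big]\le\delta[\omega]+2e(\widehat h).
\]
Combining the two displays gives $e(\widehat h)\le\frac{1-\delta}{1-5\delta}e(f)\le(1+8\delta)e(f)$.

\paragraph{Generalization.}
The function $\widehat h$ is determined by $O(1/\epsilon)$ halfspaces and $O(1/\epsilon)$ additional bits. By Lemma~\ref{lem:weights}, it belongs to a fixed class of cardinality $2^{O(p^2/\epsilon)}$. By Hoeffding's inequality and a union bound, with probability at least $1-\tau/3$, every function in this class and the function $f$ have an error rate on $S$ within $\epsilon$ of their true error.

The set $T'$ contains at most $\eta n$ points that are not clean, and it misses at most $(\eta+\epsilon)n$ points of $S$. Hence
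\[
e(f)\le\opt+\epsilon+\eta\qquad\text{and}\qquad\err(\widehat h)\le e(\widehat h)+\eta+2\epsilon .
\]
With either stopping rule, the claimed bound follows. Applying Theorem~\ref{thm:filter} with $\tau/3$ completes the proof.
\end{proof}

\begin{remark}
We have described the algorithm in exact arithmetic. Inverse-polynomial accuracy is enough for the weights, semidefinite programs, eigenvectors, and nets, since we may leave constant slack in the inequalities that involve them. Subspaces can be taken rational, so that projections and linear programs are computed exactly. The only recursion of unbounded depth is Algorithm~\ref{alg:thin}. There, we round $2g$ to a grid of mesh $\kappa/(10(p+1))$ before testing it, which keeps bit lengths polynomial. The proof of Proposition~\ref{prop:thin} leaves room for this rounding.
\end{remark}

\section{Discussion}
\label{sec:disc}

We have shown that covariate filtering, with stability required only modulo a subspace of logarithmic dimension, allows boosting to learn functions of a constant number of halfspaces on the hypercube in polynomial time. The same filter that exposes this subspace also removes the harmful outliers, so tolerance to contamination requires no separate argument.

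Our exponent is very large, and we have not made it explicit. It would be interesting to know whether time $(p/\epsilon)^{O(k)}$ is possible without noise, matching the query algorithm of~\cite{GKM12}. That algorithm also handles every product distribution, whereas our concentration arguments do not cover strongly biased coordinates. Finally, we do not know how to make the output a function of $k$ halfspaces, or how to replace halfspaces by polynomial threshold functions, for which the exceptional subspace need not have small dimension.

\appendix

\section{Auxiliary results}

We use the following form of Talagrand's convex distance inequality.

\begin{lemma}[Talagrand~\cite{Tal95}]
\label{lem:tal}
Let $\varphi:\R^p\to\R$ be convex and $\Lambda$-Lipschitz, and let $x$ be uniform on $\cube$. For all $a<b$,
\[
\P(\varphi(x)\le a)\,\P(\varphi(x)\ge b)\le\exp\Big(-\frac{(b-a)^2}{16\Lambda^2}\Big).
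\]
In particular, a deviation of at least $s$ from a median, in a given direction, has probability at most $2e^{-s^2/(16\Lambda^2)}$.
\end{lemma}

\begin{lemma}[Blumer et al.~\cite{BEHW89}]
\label{lem:net}
For a set system of VC dimension $d\ge1$ and any distribution, an i.i.d.\ sample of size $O((d/\rho)\log(2/\rho))$ meets every set of probability greater than $\rho$, with probability at least $1/2$.
\end{lemma}

The next fact is classical; see Muroga~\cite{Mur71}.

\begin{lemma}
\label{lem:weights}
Every halfspace on $\cube$ has a representation satisfying~\eqref{eq:weights}. There are at most $2^{(p+1)^2}$ halfspaces.
\end{lemma}

\begin{proof}
For a halfspace $f$, the polyhedron $\{w:f(x)\ip wz\ge1\text{ for all }x\}$ is nonempty and contains no line, so it has a vertex. The vertex solves $Mw=(1,\dots,1)^T$ for a nonsingular matrix $M\in\{\pm1\}^{(p+1)\times(p+1)}$. Thus $M$ determines $f$, and Cramer's rule gives $\|w\|_\infty\le(p+1)!$.
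\end{proof}

\begin{lemma}
\label{lem:levy}
For every $k$ and $\rho>0$, there is $A\ge2$ with the following property. Let $V$ be a random vector in $\R^k$, and let $\Gamma\succeq0$ have diagonal entries at most $1$. If
\[
\big|\E e^{\ii\ip tV}-e^{-t^T\Gamma t/2}\big|\le1/A\qquad\text{whenever }\|t\|_1\le A,
\]
then $V$ can be coupled with $G\sim\cN(0,\Gamma)$ so that $\P(\|V-G\|_\infty>\rho)\le\rho$.
\end{lemma}

\begin{proof}
Otherwise, there are counterexamples $(V_A,\Gamma_A)$ with $A\to\infty$. Along a subsequence, $\Gamma_A$ converges to some $\Gamma$. By L\'evy's continuity theorem, the laws of $V_A$ and $\cN(0,\Gamma_A)$ both converge weakly to $\cN(0,\Gamma)$, so their Prokhorov distance, with respect to $\|\cdot\|_\infty$, tends to zero. By Strassen's theorem~\cite{Str65}, two laws at Prokhorov distance less than $\rho$ have a coupling as in the statement. This is a contradiction.
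\end{proof}

\section{Results regarding stability}
\label{app:filter}

This appendix proves Theorem~\ref{thm:filter}. The filter tries to move each covariate slightly, so that the low-degree moments of the moved points match those of the uniform distribution and the displacements are concentrated in few directions. We relax this search to a semidefinite program.

\subsection{Scores}

Let $\ell\ge2$ be even. A \emph{pseudo-expectation} is a linear functional $\pE$ on polynomials of degree at most $\ell$ in variables $u_1,\dots,u_p$, reduced modulo $u_l^2=1$, such that $\pE1=1$ and $\pE q^2\ge0$ whenever $\deg q\le\ell/2$. Evaluation at a point of $\cube$ is an example. Pseudo-expectations form a compact convex set described by a semidefinite constraint of size $p^{O(\ell)}$, and each of them maps every monomial into $[-1,1]$.

Let $m\ge1$ be an integer. A \emph{test} is a pair $(W,Q)$ such that
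\begin{itemize}
\item $W$ is a $p\times p$ matrix with $0\preceq W\preceq I/m$ and $\tr W\le1$;
\item $Q$ is a multilinear polynomial of degree at most $\ell$ with $\E Q(x)=0$ and $\E Q(x)^2\le1$.
\end{itemize}
The tests also form a compact convex set. We define
\[
\score_{W,Q}(x)=\min\Big\{1,\ \min_{\pE}\pE\big[Q(u)+(x-u)^TW(x-u)\big]\Big\}.
\]

The parameters are chosen as follows. Take $\ell$ so large that
\begin{equation}
\label{eq:ell}
\frac{2(2\beta^2)^{-\ell/2}}{(\ell/2)!}\le\frac\beta4 .
\end{equation}
Let $\Lambda$ be a constant, depending only on $\beta$, such that $\E\pi(\ip vx)^2\le\Lambda^2$ for all $\|v\|\le1/\beta$ and all univariate polynomials $\pi$ of degree at most $\ell$ with coefficients in $[-1,1]$. It exists by Khintchine's inequality. Set
\begin{equation}
\label{eq:lambda}
\lambda=\frac\beta{2(4+8\Lambda+4\beta^{-3})},\qquad m=\lceil C_\lambda L\rceil,
\end{equation}
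where $C_\lambda$ is sufficiently large in terms of $\lambda$.

The family $\cZ$ consists of the sets $\{\score_{W,Q}>2\lambda\}$ for all tests, the sets $Z(w_1,\dots,w_r)$ for all separated families, and all subsets of these. Part (iii) of the theorem holds by definition.

\subsection{Proof of Theorem~\ref{thm:filter}(i)}

\begin{lemma}
\label{lem:score}
For every test, $\P(\score_{W,Q}(x)>\lambda)\le\alpha^3$.
\end{lemma}

\begin{proof}
Write $|x|_W=(x^TWx)^{1/2}$ and $s=\lambda/32$. The function $|\cdot|_W$ is convex and $m^{-1/2}$-Lipschitz. Since $\E|x|_W^2\le1$, it has a median $M\le\sqrt2$. Let
\[
X_0=\{x:\ ||x|_W-M|\le s\},\qquad X_1=X_0\cap\{Q\le\lambda/2\}.
\]
Lemma~\ref{lem:tal} gives $\P(X_0^c)\le4e^{-ms^2/16}$, which is at most $\lambda^2/10$ for large $C_\lambda$. Cantelli's inequality gives $\P(Q\le\lambda/2)\ge\lambda^2/5$. Hence $\P(X_1)\ge\lambda^2/10$.

Now let $\varphi(x)=\max_{a\in X_1}a^TWx$. This function is convex. It is $2m^{-1/2}$-Lipschitz, because $\|Wa\|\le m^{-1/2}|a|_W$. On $X_1$, we have $\varphi(x)\ge|x|_W^2\ge M^2-3s$. By Lemma~\ref{lem:tal},
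\[
\P(\varphi(x)\le M^2-4s)\le10\lambda^{-2}e^{-ms^2/64}.
\]
Suppose that $x\in X_0$ and $\varphi(x)>M^2-4s$, and let $a\in X_1$ attain $\varphi(x)$. Then
\[
|x-a|_W^2\le2(M+s)^2-2M^2+8s\le16s=\lambda/2 .
\]
Evaluation at $a$ therefore shows that $\score_{W,Q}(x)\le\lambda$. The two excluded events have total probability at most $(4+10\lambda^{-2})e^{-ms^2/64}$, which is at most $\alpha^3$ for large $C_\lambda$.
\end{proof}

\begin{lemma}
\label{lem:sep}
If $w_1,\dots,w_r$ are separated, then $\P(x\in Z(w_1,\dots,w_r))\le\alpha^3$.
\end{lemma}

\begin{proof}
Fix $J\subseteq\{1,\dots,r\}$ with $|J|\ge(1-2\kappa)r$. By separation, the Gram matrix of $(w_j)_{j\in J}$ is invertible, and the diagonal entries of its inverse are at most $4$. So at least $|J|/2\ge r/4$ eigenvalues of $\sum_{j\in J}w_jw_j^T$ are at least $1/8$. Intersect the span of the corresponding eigenvectors with $e_0^\perp$, and call the result $U$. Then $\dim U\ge r/5$. If $|\ip{w_j}z|\le\kappa$ for all $j\in J$, we have
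\[
\varphi(x):=\|\Pi_Uz\|\le\kappa\sqrt{8r}\le\sqrt r/12 .
\]

The function $\varphi$ is convex and $1$-Lipschitz, and $\E\varphi^2=\dim U$. If $M$ is a median, integrating the tail bound in Lemma~\ref{lem:tal} gives $\E(\varphi-M)^2\le64$. Thus $M\ge\sqrt{r/5}-8\ge\sqrt r/3$, since $r\ge5000$. It follows that $\P(\varphi\le\sqrt r/12)\le2e^{-r/256}$.

There are at most $(e/(2\kappa))^{2\kappa r}\le e^{r/512}$ choices of $J$. A union bound gives probability at most $2e^{-r/512}\le\alpha^3$.
\end{proof}

To pass to the sample, note that changing the test from $(W,Q)$ to $(W',Q')$ changes every score by at most
\[
(p+1)^{\ell/2}\big(\E(Q-Q')^2\big)^{1/2}+4p\|W-W'\|.
\]
So there is a net of $\exp(O(p^\ell\log(2p)))$ tests such that every set $\{\score_{W,Q}>2\lambda\}$ is contained in $\{\score_{W',Q'}>\lambda\}$ for some test $(W',Q')$ of the net. Each set $Z(w_1,\dots,w_r)$ is determined by $2r$ halfspaces, so there are at most $2^{2r(p+1)^2}$ such sets.

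By Lemmas~\ref{lem:score} and~\ref{lem:sep} and a Chernoff bound, each of these finitely many sets contains more than $2\alpha^3n$ points of $S$ with probability at most $e^{-\alpha^3n/3}$. A union bound proves part (i). \qed

\subsection{Proof of Theorem~\ref{thm:filter}(ii)}

Let $\nu_i$ be the mass of the data point with covariate $x_i$. The score is the minimum of
\[
1-b+b\,\pE\big[Q(u)+(x-u)^TW(x-u)\big]
\]
over $b\in[0,1]$ and pseudo-expectations $\pE$. This expression is affine in $(b,b\pE)$, which ranges over a compact convex set, and it is affine in the test. By the minimax theorem,
\begin{equation}
\label{eq:game}
\max_{W,Q}\sum_i\nu_i\score_{W,Q}(x_i)=\min_{(b_i,\pE_i)}\ \max_{W,Q}\Big\{\sum_i\nu_i(1-b_i)+\sum_i\nu_ib_i\pE_iQ+\tr(W\Delta)\Big\},
\end{equation}
where
\[
\Delta=\sum_i\nu_ib_i\,\pE_i\big[(x_i-u)(x_i-u)^T\big]\succeq0 .
\]
Both sides of~\eqref{eq:game} can be solved by semidefinite programming in polynomial time.

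Suppose the value exceeds $4\lambda$. We take an optimal test and return $Z=\{\score_{W,Q}>2\lambda\}$. Since scores are at most $1$, we have $\nu(Z)\ge2\lambda$.

Otherwise, we take an optimal $(b_i,\pE_i)$. Setting $W$, $Q$, or both equal to zero shows that, for every test,
\begin{equation}
\label{eq:primal}
\sum_i\nu_i(1-b_i)\le4\lambda,\qquad\sum_i\nu_ib_i\pE_iQ\le4\lambda,\qquad\tr(W\Delta)\le4\lambda .
\end{equation}
We return the span $E(\nu)$ of $e_0$ and the top $\min\{m,p\}$ eigenvectors of $\Delta$. Let $v\perp E(\nu)$ with $\|v\|\le1/\beta$, and regard $v$ as a vector in $\R^p$. Taking $W$ to be $1/m$ times the projection onto these eigenvectors gives
\begin{equation}
\label{eq:Delta}
v^T\Delta v\le4\lambda\|v\|^2\le4\lambda/\beta^2 .
\end{equation}

Fix a phase $\phi$ and let $\psi(s)=\cos(s+\phi)$. Let $\pi(s)$ be the Taylor polynomial of $\psi$ at zero of degree $\ell-1$, plus $s^\ell/\ell!$. Then $\psi(s)\le\pi(s)\le\psi(s)+2s^\ell/\ell!$ for all $s$. The even moments of $\ip vx$ are at most those of $\cN(0,\|v\|^2)$, so~\eqref{eq:ell} implies
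\[
\bar\pi:=\E\pi(\ip vx)\le\E\psi(\ip vx)+\beta/4 .
\]
For all real $s$ and $s'$, we have
\[
\psi(s)\le\psi(s')+|s-s'|\le\pi(s')+\beta/4+(s-s')^2/\beta .
\]
For fixed $s$, the difference between the right and left ends of this chain is a nonnegative univariate polynomial in $s'$ of degree at most $\ell$. It is therefore a sum of squares. Substituting $s=\ip v{x_i}$ and $s'=\ip vu$, and applying $\pE_i$, gives
\[
\psi(\ip v{x_i})\le\pE_i\pi(\ip vu)+\beta/4+\beta^{-1}\pE_i\ip v{x_i-u}^2 .
\]

The polynomial $(\pi(\ip vu)-\bar\pi)/\Lambda$ is a valid choice of $Q$, and $|\bar\pi|\le\Lambda$. So~\eqref{eq:primal} yields $\sum_i\nu_ib_i\pE_i\pi(\ip vu)\le\bar\pi+8\lambda\Lambda$. We now sum the last display with weights $\nu_ib_i$, and bound $\psi$ by $1$ on the remaining mass. By~\eqref{eq:primal}, \eqref{eq:Delta}, and~\eqref{eq:lambda},
\[
\E_\nu\psi(\ip vx)\le\bar\pi+\frac\beta4+\lambda\big(4+8\Lambda+4\beta^{-3}\big)\le\E\psi(\ip vx)+\beta .
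\]
As this holds for every phase $\phi$, the weighting $\nu$ is $\beta$-stable modulo $E(\nu)$. \qed

\end{document}
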